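\documentclass[a4paper]{amsproc}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{fac}{Fact}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\tG}{\tilde G}
\newcommand{\tH}{\tilde H}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
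\DeclareMathOperator{\DEG}{DEG}
\DeclareMathOperator{\DD}{DD}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\dv}{div}

\title{Degenerating semi-abelian schemes over arbitrary adic rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over any ring which is complete with respect to a finitely generated ideal, we classify by their periods the semi-abelian schemes whose reduction is an extension of an abelian scheme by a split torus. This extends the theorem of Mumford and Faltings--Chai, which treats generically abelian schemes over noetherian normal domains.
\end{abstract}

\maketitle

\section*{Introduction}
A degenerating abelian variety is governed by its periods. Over a complete discrete valuation ring this is the uniformization of Tate and Raynaud \cite{ray2}. Mumford \cite{mum} constructed such degenerations over bases of higher dimension. Faltings and Chai \cite{f-c} turned his construction into an equivalence between degenerating abelian varieties and degeneration data, and built the arithmetic toroidal compactifications on it.

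The equivalence is proved in \cite{f-c}, and again in \cite{lan}, for a complete noetherian normal domain and an abelian generic fibre. These hypotheses exclude infinitesimal thickenings, non-normal integral models, restrictions to boundary strata, and perfectoid rings. The analytic theory has been developed in other settings. Bosch and L\"utkebohmert \cite{b-l} uniformize abelian varieties by rigid geometry, Kaib and Werner \cite{k-w} work over valued fields of higher rank, and Nguyen-Dang, Shen and Zhao \cite{n-s-z} study rigid analytic $1$-motives over a field. But over a non-normal ring a semi-abelian scheme is not determined by its generic fibres, and it need not be polarizable. We know of no earlier classification in that case.

In this paper we prove the equivalence over every ring $R$ which is complete with respect to a finitely generated ideal. The ring need not be normal, reduced or noetherian. We assume no polarization, and no fibre has to be abelian. The degeneration data must be changed for this to hold: the period lattice becomes a constructible sheaf, the toric parts of the fibres have to be recorded, and symmetry and positivity are required only on a proper covering of $\Spec R$.

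Two new arguments are needed. The theta functions by which Faltings and Chai define the periods are not available, so we first define periods at Artinian points and then show that they are algebraic. Mumford's construction is not available either, so we start from the theorem of Faltings and Chai over the normalization and return to $R$ by deformation and gluing.

Section 1 contains the definitions and the main result, Theorem \ref{main}. In section 2 we construct the Raynaud extension over a non-normal base. In section 3 we construct the uniformization map on Artinian points and give a criterion for algebraicity, Lemma \ref{principle}. In section 4 we attach a degeneration datum to a semi-abelian scheme, see Theorem \ref{periods}, and prove that this functor is an equivalence.

\section{Setting-up}
An \textbf{adic ring} is a ring $R$ which is complete and separated for the topology defined by a finitely generated ideal $I$. A morphism $R\to R'$ of adic rings is always assumed to be adic, i.e. $IR'$ defines the topology of $R'$. Put $S=\Spec R$, $S_0=\Spec R/I$ and $S^\circ=S\setminus S_0$. For an $S$-scheme $Z$ put $Z^\circ=Z\times_SS^\circ$. Formal completions are $I$-adic unless we say otherwise. Group laws are written additively.

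Let $\DEG(R)$ be the category of semi-abelian schemes $G$ over $S$ such that $G\times_SS_0$ is an extension of an abelian scheme by a split torus. The morphisms are all homomorphisms. By the rigidity of tori \cite[IX, 3.6]{sga3}, this category does not depend on the choice of $I$.

Consider an extension
\begin{equation}\label{ext}
0\to T\to\tG\to B\to0
\end{equation}
over $S$, where $B$ is an abelian scheme and $T$ is a split torus with character lattice $X$ and cocharacter lattice $N$. It is classified by a homomorphism $c:X\to B^t(S)$. Let $L$ be a lattice and $Z$ an $S$-scheme. As in \cite[III.2]{f-c}, a homomorphism $u:L\to\tG(Z)$ amounts to a homomorphism $c^t:L\to B(Z)$ and a trivialization $\tau$ of the biextension $(c^t\times c)^*\mc P^{-1}$ of $L\times X$, where $\mc P$ is the Poincar\'e biextension.

Let $\phi:L\to X$ be a homomorphism and $\lambda$ a polarization of $B_Z$. We call $u$ \textbf{symmetric} if $\lambda c^t=c\phi$ and $\tau(y,\phi y')=\tau(y',\phi y)$ for all $y,y'\in L$. We call a homomorphism $Q:L\to N$ \textbf{positive} if the form $\langle\phi y',Qy\rangle$ is symmetric and positive semi-definite, with radical $\ker Q$. A sum of positive homomorphisms is positive, and its kernel is the intersection of their kernels.

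\begin{defn}\label{datum}
Let $M=(\tG,N_\bullet,Y,u)$ consist of an extension (\ref{ext}), a family $N_\bullet=(N_s)_{s\in S}$ of subgroups of $N$, a constructible \'etale sheaf $Y$ of $\Z$-modules on $S$, and a homomorphism $u:Y\to\tG$.

We say that $M$ is \textbf{standard} over an $S$-scheme $Z$ if there are $L,\phi,\lambda$ as above, positive homomorphisms $Q_1,\dots,Q_r$, and sections $f_1,\dots,f_r$ of line bundles on $Z$, with the following properties.
\begin{enumerate}[(a)]
\item The pullback of $Y$ to $Z$ is the subsheaf of the constant sheaf $L$ with stalks
$$Y_z=\bigcap_{f_i(z)=0}\ker Q_i,$$
and $N_z=\phi(Y_z)^\perp$. Here $N_z$ means $N_s$ for the image $s$ of $z$.
\item Zariski locally on $Z$, after trivializing the line bundles, there is a symmetric $u_0:L\to\tG(Z)$ such that for all $y\in L$
\begin{equation}\label{std}
u(y)=u_0(y)+\sum_i(Q_iy)(f_i)
\end{equation}
on the open set $W_y=\{z\mid y\in Y_z\}$. Terms with $Q_iy=0$ are omitted.
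\end{enumerate}
We call $M$ a \textbf{degeneration datum} if $Y|_{S_0}=0$, and $M$ is standard over each of finitely many proper, finitely presented $S$-schemes whose images cover $S$. A morphism $M_1\to M_2$ is a pair of homomorphisms $\tG_1\to\tG_2$ and $Y_1\to Y_2$ which commute with $u_1,u_2$ and carry $N_{1,s}$ into $N_{2,s}$ for all $s$. We denote this additive category by $\DD(R)$.
\end{defn}

In a standard datum, the symmetry of the forms gives
\begin{equation}\label{toricQ}
Q_i(L)\subset N_z\quad\text{whenever }f_i(z)=0.
\end{equation}

We call $R$ \textbf{small} if it is noetherian and $R/I$ is finitely generated over $\Z$. A small ring is a quotient of some $\Z[x_1,\dots,x_n][[t_1,\dots,t_m]]$, hence it is excellent \cite{val}.

\begin{thm}\label{main}
For every adic ring $R$ there is an equivalence of categories
$$\Per:\DEG(R)\longrightarrow\DD(R),\qquad G\longmapsto(\tG,N_\bullet,Y,u),$$
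compatible with base change in $R$. The groups $G$ and $\tG$ have the same formal completion, and $N_s$ is the cocharacter lattice of the toric part of $G_s$. If $R$ is a small normal domain and $G$ is generically abelian, then the generic fibre of $u$ is the period map of Faltings and Chai.
\end{thm}

The following examples explain the shape of Definition \ref{datum}.

\begin{ex}
Let $R=\F_p[[t^2,t^3]]$ and $\tG=\Gm$. Let $Y$ be the extension by zero of $\Z$ from the generic point $\eta$, with $u(1)=t$ and $N_\eta=0$. This is standard over $\F_p[[t]]$. So the Tate curve with period $t$ has a semi-abelian model over $R$, although $t\notin R$. Similarly $t+\varepsilon t^{-n}$ is a period over $\F_p[[t]][\varepsilon]/(\varepsilon^2)$ for every $n$. Thus the positivity condition of \cite{f-c} cannot be imposed on $R$ itself.
\end{ex}

\begin{ex}
Over $\F_p[[t]]$, let $G_1=\Gm$ and let $G_2$ be the semi-abelian model of a Tate curve. The identity map $\tG_1\to\tG_2$ respects the periods, but $\Hom(G_1,G_2)=0$. Thus $N_\bullet$ cannot be omitted.
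\end{ex}

\begin{lem}\label{limit}
It is enough to prove Theorem \ref{main} for small rings.
\end{lem}
\begin{proof}
Send $t_1,\dots,t_m$ to generators of an ideal of definition, and $x_1,\dots,x_n$ to any elements of $R$. The image of $\Z[x][[t]]$ in $R$ is a small ring $R_\alpha$. Ordered by adic inclusions, these rings form a filtered system with union $R$. All the structures in the definitions of $\DEG(R)$ and $\DD(R)$ are finitely presented or constructible. For $s\mapsto N_s$ this follows from (a) and Chevalley's theorem. By \cite[IV, \S8]{ega} and \cite[IX, 2.7]{sga4}, each category is therefore the filtered colimit of the corresponding categories over the $R_\alpha$. Equivalences compatible with base change pass to the colimit.
\end{proof}

\emph{Until the end of the proof of Theorem \ref{main}, all adic rings are small.} We use the normal case in the following form.

\begin{fac}\label{fc}
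Let $R$ be a normal domain with fraction field $K$, and assume $I\ne0$.
\begin{enumerate}[(a)]
\item A homomorphism between the generic fibres of two semi-abelian schemes extends over $S$. The toric part of the generic fibre of a semi-abelian scheme extends to a closed subtorus \cite[I.2.7, I.2.9]{f-c}.
\item The category of $H\in\DEG(R)$ with $H_K$ abelian is equivalent to the following category of triples $(\tH,L,\iota)$. Here $\tH$ is an extension as in (\ref{ext}), $L$ is a lattice of the same rank as $X$, and $\iota:L\to\tH(K)$ is a homomorphism for which $c^t$ extends over $S$. It is required to be symmetric for some $(\phi,\lambda)$ such that, for $y\ne0$, the section $\tau(y,\phi y)$ is regular on $S$ and vanishes at the points of $S_0$. The groups $H$ and $\tH$ have the same formal completion. See \cite[II.1, III.7.1, III.7.2]{f-c} and \cite[Chap. 4]{lan}.
\item For $\ell$ invertible in $K$, the $\ell$-adic Tate module of $H_K$ is that of the $1$-motive $[L\to\tH_K]$ \cite[III.7.3]{f-c}.
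\item Let $U\subset S$ be the open set over which $H$ is abelian. The equivalence commutes with base change to a complete discrete valuation ring whose generic point maps to $U$. Over such a ring, the isomorphism of formal completions extends to a surjective \'etale homomorphism of rigid groups $\tH^\an\to H^\an$ with kernel $\iota(L)$. See \cite[Chap. III]{f-c}, \cite{ray2} and \cite{b-l}.
\end{enumerate}
\end{fac}

\section{Raynaud extensions and toric parts}
In this section we construct the first two entries of $\Per(G)$.

\begin{lem}\label{descent}
Let $G_1,G_2\in\DEG(R)$.
\begin{enumerate}[(a)]
\item A homomorphism $G_1\to G_2$ is determined by its formal completion.
\item Let $R\subset R'$ be a finite extension. A homomorphism $\beta:G_{1,R'}\to G_{2,R'}$ whose formal completion is defined over $R$ is itself defined over $R$.
\end{enumerate}
\end{lem}
\begin{proof}
An open subset of $G_1$ which contains $G_1\times_SS_0$ contains the unit section, hence the generic point of every fibre. So it contains all associated points of $\mc O_{G_1}\otimes_RE$, for every finite $R$-module $E$. Part (a) follows, since two maps with the same completion agree on such an open subset.

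For (b), the two pullbacks of $\beta$ to $R'\otimes_RR'$ agree by (a). Hence $\beta$ descends to a continuous map $G_1\to G_2$. We must show that for every local function $a$ on $G_2$, the image of $\beta^*a$ in $\mc O_{G_1}\otimes_R(R'/R)$ is zero. This holds on an open subset of $G_1$, which contains $G_1\times_SS_0$ by assumption. We conclude by taking $E=R'/R$.
\end{proof}

Suppose that $R$ is a normal domain and $G\in\DEG(R)$. Let $T'\subset G$ be the subtorus of Fact \ref{fc} (a). It is split, since it is isotrivial and its reduction is split. By \cite[Cor. 3.11]{sum}, $G$ is covered by $T'$-stable affine open sets. So we have an exact sequence in $\DEG(R)$
\begin{equation}\label{GH}
0\to T'\to G\to H\to0
\end{equation}
with $H$ generically abelian. The scheme $H$ is quasi-projective \cite[XI, 1.13]{ray1}, and so is $G$. For general $R$ we apply this to the normalization. By \cite[Cor. 48]{kol}, every finite subset of an object of $\DEG(R)$ then lies in an affine open set.

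We call $R$ \textbf{primary} if it has only one associated prime and $R_\red$ is normal. For a primary ideal $\mf q$, the ring $R/\mf q$ has a finite primary extension inside its total ring of fractions. Let $R'$ be a product of such extensions, one for each isolated primary component of $0\subset R$. We call $R\to R'$ a \textbf{primary modification}.

\begin{lem}\label{glue}
Let $R\to R'$ be a primary modification, with $R\neq0$.
\begin{enumerate}[(a)]
\item Some nonzero ideal $\mf a\subset R$ maps isomorphically onto an ideal of $R'$.
\item Objects of $\DEG(R')$ and $\DEG(R/\mf a)$, with an isomorphism over $R'/\mf a$, glue to a semi-abelian scheme over $R$.
\item Compatible isomorphisms over $R'$ and $R/\mf a$ between two smooth formal group schemes over $R$ glue to an isomorphism over $R$.
\end{enumerate}
\end{lem}
\begin{proof}
The kernel and the cokernel of $R\to R'$ are killed by an element $h$ outside the minimal primes, and $h$ is not a zero divisor in $R'$. For $r'\in R'$ choose $r\in R$ mapping to $hr'$. The elements $hr$ form an ideal $\mf a$ which maps isomorphically onto $h^2R'$. This proves (a), and $R=R'\times_{R'/\mf a}R/\mf a$.

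The pushout of the two schemes in (b) is a scheme by \cite[Thm. 5.4]{fer}. By \cite[Thm. 2.2]{fer} it is flat over $R$ and has the given base changes. Hence it is smooth and separated. Its products over $R$ are again pushouts, so the group laws glue. For (c), the isomorphisms glue over the fibre product of the three rings reduced modulo $I^n$. By the Artin--Rees lemma, these fibre products are pro-isomorphic to the rings $R/I^n$.
\end{proof}

\begin{prop}\label{raynaud}
For $G\in\DEG(R)$ there is a unique extension $\tG$ as in (\ref{ext}) with the same formal completion as $G$. It is functorial and commutes with base change.
\end{prop}
\begin{proof}
The formal completion of $G$ is an extension of a formal abelian scheme $\hat B$ by a split formal torus. Homomorphisms of abelian schemes and sections of their duals algebraize uniquely \cite[III, 5.4.1]{ega}. So it is enough to algebraize $\hat B$.

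For a normal domain apply Fact \ref{fc} (b) to $H$ in (\ref{GH}); if $I=0$ there is nothing to prove. Next let $J^2=0$, and suppose that $\hat B$ algebraizes to $B$ over $R/J$. The lifts of $B$ to $R$ form a nonempty torsor under the finite module $\Lie B^t\otimes\Lie B\otimes J$ \cite[A.1.1]{ill}. The formal lifts form a torsor under its completion, which is the same module. This settles the case of primary rings. The general case follows from Lemma \ref{glue} by noetherian induction.
\end{proof}

In particular $G(R)=\tG(R)$. The infinitesimal neighbourhoods of the unit sections of $G$ and $\tG$ are finite over $R$, so they are isomorphic. Hence over any noetherian $S$-scheme $W$ we identify the \textbf{infinitesimal sections} of $G$ and $\tG$, i.e. those which vanish on $W_\red$.

Every $\nu\in N$ gives a formal homomorphism from $\Gm$ to $G$. We say that $\nu$ is \textbf{algebraic} over $R$ if this is the completion of a homomorphism $\Gm\to G$. For a point $s\in S$ with prime ideal $\mf p$, let $N_s$ be the group of those $\nu$ which are algebraic over $R/\mf p$. For $s\in S_0$ we have $N_s=N$.

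\begin{lem}\label{toric}
The subgroup $N_s$ is saturated, and it maps isomorphically onto the cocharacter lattice of the geometric fibre $G_{\bar s}$. Its formation commutes with base change. If $\nu\in N_s$ for all $s\in S$, then $\nu$ is algebraic over $R$.
\end{lem}
\begin{proof}
If $n\nu$ is algebraic, it kills $\mu_n$, because this can be checked formally. So $N_s$ is saturated. The map to the cocharacter lattice is injective, since $R/\mf p$ is a domain. A cocharacter of $G_{\bar s}$ extends, by Fact \ref{fc} (a), over the normalization $R'$ of $R/\mf p$ in a finite field extension. As $\Spec R'/IR'$ is connected, its completion is given by an element of $N$. It descends to $R/\mf p$ by Lemma \ref{descent}. This proves bijectivity, which implies the compatibility with base change.

For the last statement apply Lemma \ref{descent} to $R_\red\subset\prod R/\mf p$, with $\mf p$ minimal, and then lift to $R$ by \cite[IX, 3.6]{sga3}.
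\end{proof}

\section{The uniformization map}
Fix $G\in\DEG(R)$. We first extend the formal cocharacters of $G$ to annuli of any radius. For abelian schemes this is due to Raynaud and to Bosch and L\"utkebohmert \cite{ray2,b-l}. We follow the method of approximation of \cite{b-l,lut}, but make no use of properness.

We say that $G$ \textbf{has coordinates} if the unit section lies in an affine open set, on which there are functions giving a basis of its conormal module. This holds Zariski locally on $S$.

Let $f\in I$. Give $R[1/f]$ the norm for which $|a|\le2^{-n}$ if and only if $a$ lies in $f^n$ times the image of $R$. For $\rho\ge1$ let $\mc A_\rho$ be the Banach ring of series $\sum_{m\in\Z}a_mz^m$ over $R[1/f]$ with $|a_m|\rho^{|m|}\to0$, with the norm $|\cdot|_\rho=\max|a_m|\rho^{|m|}$. Thus $\mc A_\rho\subset\mc A_1=\hat{\mc A}[1/f]$, where $\hat{\mc A}$ is the $f$-adic completion of $R[z^{\pm1}]$.

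Suppose that $\nu\in N_s$ for all $s\in V(f)$. By Lemma \ref{toric}, $\nu$ is algebraic over every $R/f^n$. So it defines a point $\hat\nu\in G(\hat{\mc A})$.

\begin{lem}\label{annulus}
Assume that $G$ has coordinates. For every $\rho\ge 1$, the image of $\hat\nu$ in $G(\mc A_1)$ comes from a unique point of $G(\mc A_\rho)$.
\end{lem}
\begin{proof}
Uniqueness holds because $G$ is separated. For existence we may assume that $f$ is not a zero divisor.

Let $\mc A^\dagger=\hat{\mc A}\cap\bigcup_{\rho>1}\mc A_\rho$. Any finitely many elements $a_i\in f\mc A^\dagger$ satisfy $|a_i|_\rho<1$ for $\rho$ close to $1$. So $1+a_i$ is a unit of $\mc A^\dagger$. Moreover $x^n(x-1)+\sum_{i\le n}a_ix^i$ has a root in $1+f\mc A^\dagger$, by the contraction principle in $\mc A_\rho$. Hence $(\mc A^\dagger,f)$ is a henselian pair \cite[Tag 09XI]{stacks}. Since $R[z^{\pm1}]$ is excellent, Artin--Popescu approximation \cite[Tag 0AH5]{stacks} gives a point of $G$ over its henselization along $f$ which is congruent to $\hat\nu$ modulo $f$. We get $\gamma\in G(\mc A^\dagger)$ with $\gamma\equiv\hat\nu$ modulo $f$.

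Put $\delta=\hat\nu-\gamma$. In the coordinates, $\delta$ is a vector with entries in $f\hat{\mc A}$. Write $\oplus$ and $\ominus$ for the formal group operations on such vectors. Since $\hat\nu$ is a homomorphism, the vector
$$\kappa(z,w)=\delta(z)\ominus\delta(zw)$$
gives the coordinates of the point $\gamma(zw)-\gamma(z)-\hat\nu(w)$. This point is defined over the analogue of $\mc A^\dagger$ in which $z$ has radius $\rho>1$ and $w$ has radius $1$, and it is zero modulo $f$. So $\theta=|\kappa|_\rho<1$ for some $\rho>1$.

Let $h(z)$ be the coefficient of $w^0$ in $\kappa$. Then $|h|_\rho\le\theta$. We have
$$\kappa(z,ww')=\kappa(z,w)\oplus\kappa(zw,w').$$
Taking the coefficient of $w'^{\,0}$ gives $h(z)=\kappa(z,w)+h(zw)$ up to an error of norm at most $\theta^2$. So if we replace $\delta$ by $\delta\ominus h$, the new $\kappa$ has norm at most $\theta^2$, for the same $\rho$. Repeat this step. The corrections converge to a vector $h_\infty$ over $\mc A_\rho$, and $\delta\ominus h_\infty$ is independent of $z$. Thus $\delta$ has entries in $\mc A_\rho$ of norm less than $1$. It defines a point of $G(\mc A_\rho)$, and so does $\hat\nu=\gamma+\delta$.

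Finally, $z\mapsto z^2$ makes $\mc A_\rho$ a $\mu_2$-torsor over $\mc A_{\rho^2}$. The point $2\hat\nu(z)=\hat\nu(z^2)$ of $G(\mc A_\rho)$ is $\mu_2$-invariant, as one checks over $\mc A_1$. So it descends, and we may replace $\rho$ by $\rho^2$ as often as we like.
\end{proof}

Evaluating at $z=t$, with $\rho\ge\max(|t|,|t^{-1}|)$, we obtain a map
$$e_\nu:R[1/f]^\times\to G(R[1/f]).$$
Identities between such series can be checked in radius $1$. Hence $e_\nu$ is a homomorphism, is additive in $\nu$, is natural in $G$ and $R$, and depends on $f$ only through $V(f)$. On $R^\times$ it is the map $\nu:R^\times\to\tG(R)=G(R)$.

A \textbf{test ring} is an Artinian local $R$-algebra $C$ of finite type with $IC=C$. If $\mf p$ is the kernel of the map from $R$ to its residue field $k$, then $R/\mf p$ is a complete local domain of dimension one with finite residue field. So $k$ is a local field. Let $C^+\subset C$ be the preimage of its valuation ring. Then $C^+$ is a filtered union of finite local $R$-algebras $C_0$ with $C=C_0[1/f]$, for any $f\in I$ which is invertible in $C$. We note three consequences.
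\begin{enumerate}[(i)]
\item For a morphism $R\to R'$, every test ring of $R'$ is a test ring of $R$.
\item If $Z$ is proper over $S$, then $Z(C)=Z(C^+)$.
\item A scheme $W$ of finite type over $S^\circ$ is Jacobson, and the rings $\mc O_{W,w}/\mf m_w^n$ at its closed points are test rings. So a morphism from $W$ to an $S$-scheme of finite type is determined by its values on test rings.
\end{enumerate}

By (ii) we have $\tG(C)=\tG(C^+)+T(C)$, and the two subgroups meet in $T(C^+)$. Lemma \ref{annulus} applies to every $\nu\in N$ over the rings $C_0$. So the maps $e_\nu$ and the identification $\tG(C^+)=G(C^+)$ define a homomorphism
$$p:\tG(C)\to G(C),$$
which is natural in $C$ and $G$. It is the identity on infinitesimal points, and also when $G$ is a torus. We call the elements of its kernel \textbf{periods}.

\begin{prop}\label{local}
Let $C$ be a test ring with residue field $k$, lying over $s\in S^\circ$.
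\begin{enumerate}[(a)]
\item Every period in $\tG(k)$ lifts to a unique period in $\tG(C)$.
\item If $C=k$ or $C=k[\varepsilon]$, with $R$ mapping to $\mc O_k$ or $\mc O_k[\varepsilon]$, then $p$ is induced by a homomorphism of rigid groups $\tG_C^\an\to G_C^\an$.
\item The periods in $\tG(k)$ form a lattice $\Pi_s$ of rank $\rk N/N_s$, independent of $k$, and $G_k^\an=\tG_k^\an/\Pi_s$.
\end{enumerate}
\end{prop}
\begin{proof}
For (a), take any lift $x$. Then $p(x)$ is infinitesimal, and the required period is $x-p(x)$. For (b), Lemma \ref{annulus} gives a homomorphism $T^\an\to G^\an$. It extends to $\tG^\an$, which is the pushout of the generic fibre of the formal completion along the inclusion of the unit torus in $T^\an$.

For (c), use (\ref{GH}) over $\mc O_k$. For $H$, the map $p$ agrees with that of Fact \ref{fc} (d) on an open subgroup, hence everywhere. Since $p$ is the identity on $T'$, the map $\tG^\an\to G^\an$ is the pullback of $\tH^\an\to H^\an$.
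\end{proof}

Let $W$ be of finite type over $S^\circ$, and let $P$ be a separated $S$-scheme of finite type. A \textbf{family} $\sigma$ from $W$ to $P$ is a collection of maps $W(C)\to P(C)$ natural in the test ring $C$. It is \textbf{algebraic} if it comes from a morphism $W\to P$. For example, a section $x\in\tG(W)$ defines a family $p(x)$ from $W$ to $G$. The next lemma glues algebraic pieces defined over formal charts; compare \cite{a-y} for related gluing results.

\begin{lem}\label{principle}
Let $Z$ be proper over $S$, let $W\subset Z^\circ$ be open, and let $\sigma$ be a family from $W$ to $P$. Let $Z'\to Z$ be proper and surjective, and let $(Z'_j)$ be an open covering of $Z'$. Suppose that $\sigma$ is algebraic on $W_A=W\times_Z\Spec A$, for every morphism $R\to A$ of small rings and every $S$-morphism $\Spec A\to Z$ whose restriction to $\Spec A_\red$ lifts to some $Z'_j$. Then $\sigma$ is algebraic.
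\end{lem}
\begin{proof}
By Chow's lemma we may assume that $Z'$ is closed in $\mathbb P^r_Z$. The hypothesis is unchanged if we replace $Z'$ by an infinitesimal neighbourhood. We claim that a large enough neighbourhood is schematically dominant over $Z$. Let $\xi$ be an associated point of $Z$, and let $\xi'\in Z'$ lie over it. The map $\mc O_{Z,\xi}\to\mc O_{\mathbb P^r_Z,\xi'}$ is injective. So the largest submodule of finite length of $\mc O_{Z,\xi}$ meets $\mf m_{\xi'}^n$ trivially for large $n$. As there are finitely many $\xi$, the claim follows.

We first show that $\sigma$ is algebraic on $W'=W\times_ZZ'$. Choose a compactification $\bar P$ of $P$ over $S$. Let $A$ be the completion of the ring of an affine open subset of some $Z'_j$. Let $\Gamma_A\subset\bar P_A$ be the schematic closure of the graph of $\sigma$ on $W_A$. Its formation commutes with the flat maps between such completions. So the formal completions of the $\Gamma_A$ glue. By Grothendieck's existence theorem \cite[III, 5.1.8]{ega}, they come from a closed subscheme $\Gamma\subset\bar P\times_SZ'$ whose base change to each $A$ is $\Gamma_A$. Since $Z'$ is proper, finitely many of the $\Spec A$ form a faithfully flat covering of it. Hence $\Gamma$ is, over $W'$, the graph of a morphism $\sigma':W'\to P$. It induces $\sigma$, because by (ii) every test point of $W'$ lifts to some $W_A$.

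Now we descend along $\pi:W'\to W$. The fibre over a closed point $w$ is sent by $\sigma'$ to the single point $\sigma(w)$. As $\pi$ is proper, after localizing on $W$ we may assume that $P$ is affine. Let $a$ be a function on $P$. At each closed point $w$, the family $\sigma$ defines an element $a_w\in\hat{\mc O}_{W,w}$. By the theorem on formal functions, $\sigma'^*a$ and $a_w$ have the same image in the completed stalk of $\pi_*\mc O_{W'}$. So $\sigma'^*a$ vanishes in the coherent sheaf $\pi_*\mc O_{W'}/\mc O_W$. Thus $\sigma'$ descends to $W$, and the descended morphism induces $\sigma$.
\end{proof}

Let $Z$ be an $S$-scheme and $W\subset Z^\circ$ an open set. We call $x\in\tG(W)$ \textbf{elementary} on $Z$ if
$$x=g+\sum_i\nu_i(f_i)\quad\text{on }W_\red,$$
where $g\in\tG(Z_\red)$, the $f_i$ are functions on $Z_\red$ which are invertible on $W$, and $\nu_i\in N_z$ whenever $f_i(z)=0$.

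\begin{prop}\label{elementary}
Let $Z$ be proper over $S$, let $W\subset Z^\circ$ be open, and let $x\in\tG(W)$. If $x$ becomes elementary Zariski locally on a proper surjective $Z$-scheme, then $p(x)$ is algebraic.
\end{prop}
\begin{proof}
Let $a_1,\dots,a_m$ generate $I$. The subscheme of $\mathbb P^{m-1}_S$ given by $a_iT_j=a_jT_i$ surjects onto $S$, and $I$ is locally principal on it. By Lemma \ref{principle} we may therefore assume that $Z=S$, that $x$ is elementary, that $S_0=V(a)$ as a set for some $a\in I$, and that $G$ has coordinates.

Lift $g$ and the $f_i$ to $R$. Then $x=g+\sum\nu_i(f_i)+\delta$ with $\delta$ infinitesimal. Lemma \ref{annulus} applies to $\nu_i$ and $f=af_i$, and this element is invertible on $W$. So $p(x)$ is induced by the section $g+\sum e_{\nu_i}(f_i)+\delta$ of $G(W)$.
\end{proof}

\section{Construction of the equivalence}

\subsection{}
In this subsection we construct $\Per(G)$. For $W$ of finite type over $S^\circ$, put
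$$\mc Y(W)=\{x\in\tG(W)\mid p(x)=0\}.$$
Restrict $\mc Y$ to the \'etale site of $S^\circ$, and let $Y$ be its extension by zero to $S$. Let $u:Y\to\tG$ be the inclusion.

\begin{thm}\label{periods}
The quadruple $\Per(G)=(\tG,N_\bullet,Y,u)$ is a degeneration datum. It is functorial in $G$ and commutes with base change.
\end{thm}

We postpone the proof until the normal case has been treated. Let $v$ be a discrete valuation of a field $K$ over $R$, with $v\ge0$ on $R$. Then $\tG(K)/\tG(\mc O_v)=N$. So a homomorphism $L\to\tG(K)$ induces $Q_v:L\to N$. For a prime divisor $D$ we write $Q_D$. The next lemma uses cone decompositions in the manner of \cite[Chap. IV]{f-c}.

\begin{lem}\label{cones}
Let $Z$ be a normal integral scheme, proper over $S$, with function field $K$. Let $u:L\to\tG(K)$ be symmetric. Suppose that $c^t$ extends over $Z$ and that $Q_D$ is positive for every prime divisor $D$ of $Z$. Then there are a normal proper birational $Z'\to Z$, positive homomorphisms $Q_i$, and effective Cartier divisors $E_i$ on $Z'$, such that (\ref{std}) holds locally on $Z'$ for local equations $f_i$ of $E_i$ and a regular symmetric $u_0$.
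\end{lem}
\begin{proof}
Each $u(y)$ is a rational section of a $T$-torsor on $Z$. So $\dv u=\sum Q_D\cdot D$ is a Cartier divisor with coefficients in $\Hom(L,N)$. The cone $\Delta$ spanned by the $Q_D$ contains no line, and its lattice points are positive. Choose a regular subdivision of $\Delta$, with primitive generators $Q_i$. Write $Q=\sum\gamma_i(Q)Q_i$ for $Q\in\Delta$, where the functions $\gamma_i\ge0$ are integral linear forms on each cone.

Choose finitely many integral linear forms $m$ which define all the cones. Blow up the fractional ideals $\mc O+\mc O(m(\dv u))$ and normalize. On the resulting $Z'$, each $m(\dv u)$ is locally effective or anti-effective. For a prime divisor $D'$ of $Z'$ we have $Q_{D'}\in\Delta$, since a form which is nonnegative on $\Delta$ gives an effective Cartier divisor. On a small open set, any cone which contains the sum of the $Q_{D'}$ contains each of them, by the sign conditions. Hence $E_i=\sum\gamma_i(Q_{D'})D'$ is an effective Cartier divisor, and $\dv u=\sum Q_i\cdot E_i$. The homomorphism $u_0$ defined by (\ref{std}) is symmetric and has divisor zero, so it is regular.
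\end{proof}

\begin{prop}\label{normalperiods}
Let $R$ be a normal domain. There are a proper birational $S'\to S$ and a standard quadruple $(\tG,N_\bullet,Y',u')$ over $S'$, such that $Y'$ vanishes over $S_0$, the map $u'$ takes values in periods, and $Y'_s\to\Pi_s$ is bijective at every closed point $s$ of $S'^\circ$. The generic fibre of $u'$ lifts the period map $\iota$ of the quotient $H$ in (\ref{GH}).
\end{prop}
\begin{proof}
If $I=0$, take $L=0$ and any polarization of $B$. Assume $I\neq0$. Let $L,\iota,\phi,\lambda,U$ be attached to $H$ by Fact \ref{fc}. We have $\tH=\tG/T'$.

\emph{Step 1: the toric parts.} Assume first that $G=H$. Lemma \ref{cones} applied to $\iota$ gives a scheme $Z$, with $Q_i$ and $f_i$. Define $Y'$ and $W_y$ as in Definition \ref{datum}. By Fact \ref{fc} (b), $Y'$ vanishes over $S_0$.

Let $v$ be a discrete valuation of the function field with centre $s\in Z$. Then $Q_v=\sum v(f_i)Q_i$, so $Y'_s=\ker Q_v$. Let $\ell$ be invertible at $s$. By Fact \ref{fc} (c), the monodromy operator at $v$ on the rational $\ell$-adic Tate module is given by $Q_v$. Its image is the rational Tate module of the toric part of $H_s$ \cite[IX, 2.4, 3.5]{sga7}. Hence $N_s\otimes\Q=Q_v(L)\otimes\Q$. By symmetry this says that $N_s=\phi(Y'_s)^\perp$.

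By (\ref{toricQ}), $\iota(y)\in\tH(W_y)$ is locally elementary for $y\ne0$. So $p(\iota(y))$ is algebraic by Proposition \ref{elementary}. It vanishes at the closed points over $U$ by Fact \ref{fc} (d), hence everywhere.

\emph{Step 2: all periods are obtained.} Still assume $G=H$, and let $s\in Z^\circ$ be closed. The valuation $v_s$ of the local field $k(s)$ has a centre on $Z$ over $S_0$. For $0\ne y\in Y'_s$ it follows that $\langle\phi y,Q_{v_s}y\rangle>0$. So $Y'_s\to\Pi_s$ is injective. Both groups have rank $\rk N/N_s$. Thus for $0\neq z\in\Pi_s$ we have $nz=\iota(y)(s)$ for some $n>0$ and $0\ne y\in Y'_s$.

Let $W$ be the reduced finite $W_y$-scheme of points $x$ with $nx=\iota(y)$. It is dense and open in a finite $Z$-scheme. Normalize the components of the latter in fields containing $n$-th roots of all the local equations $f_i$. Locally $x-\sum(Q_iy)(f_i^{1/n})$ is an $n$-th division point of $u_0(y)$, so it is regular. By Proposition \ref{elementary}, $p(x)$ is algebraic on $W$.

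By Proposition \ref{local} (a), the lifts of $z$ define a morphism $\Spec\hat{\mc O}_{Z,s}\to W$ along which $p(x)$ vanishes. So the zero locus of $p(x)$ dominates $Z$, and it has a closed point over $U$. At that point $x=\iota(y_1)$ for some $y_1\in L$, by Fact \ref{fc} (d). Then $y=ny_1$. Since $Y'_s$ is saturated, we get $y_1\in Y'_s$ and $z=\iota(y_1)(s)$.

\emph{Step 3: general $G$.} Apply the first two steps to $H$. At a test point of $W_y$, let $x$ be any lift of $\iota(y)$ to $\tG$. Then $p(x)$ lies in $T'$, and $u'(y)=x-p(x)$ is the unique period of $G$ lifting $\iota(y)$. Locally on $Z$ we get an elementary lift $x$ by lifting $u_0(y)$ and the nonzero $Q_iy$, because the toric part of $G_s$ is the preimage of that of $H_s$. By Proposition \ref{elementary} and Lemma \ref{principle}, $u'(y)$ is algebraic on $W_y$.

The homomorphism $u'$ is symmetric, since the characters $\phi(y)$ are trivial on $T'$. If $\iota(y)$ is regular at a prime divisor $D$ of $Z$, then $D$ meets $W_y$, so $u'(y)$ is regular at $D$ too. Therefore the $Q_D$ attached to $u'$ are positive. A second application of Lemma \ref{cones} gives $S'\to Z$. The kernels of the $Q_v$ are the same for $u'$ and for $\iota$. So the remaining assertions follow from those for $H$.
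\end{proof}

\begin{proof}[Proof of Theorem \ref{periods}]
By Proposition \ref{local} (a), two sections of $\mc Y$ which agree at a closed point agree near it. So on any scheme of finite type over $S^\circ$, the \'etale stalk of $\mc Y$ at a closed point $s$ injects into $\Pi_s$. If all these maps are surjective on some scheme, then the restriction of $\mc Y$ to it commutes with base change. Indeed, an isomorphism of \'etale sheaves on a Jacobson scheme can be checked at closed points.

Let $S'$ be the disjoint union of the schemes given by Proposition \ref{normalperiods} for the normalizations of the irreducible components of $S$. Then $Y'=\mc Y$ on $S'^\circ$, and this remains true after base change. We show that every $y\in\Pi_s$, for $s\in S^\circ$ closed, extends to a period on an \'etale neighbourhood of $s$.

The element $y$ gives a section of $Y'$ on the fibre $S'_s$. By proper base change \cite[XII, 5.1]{sga4}, it extends to a section $y'$ over $W\times_SS'$, for an affine \'etale neighbourhood $W\to S^\circ$ of $s$. The two pullbacks of $y'$ to $W\times_SS'\times_SS'$ agree near the fibre over the marked point. After shrinking $W$ they agree everywhere. So at every closed point $w\in W$, the section $y'$ descends to a period $y_w\in\Pi_w$. Lifting these periods to test rings defines a family $\sigma$ from $W$ to $\tG$.

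Embed $W$ as an open subscheme in a finite $S$-scheme $Z$. Let $Z'$ be the disjoint union of the irreducible components of $Z\times_SS'$. On each component $y'$ is given by a single element of $L$. So $u'(y')$ is locally elementary on $Z'$, by (\ref{toricQ}). Let $A$ be as in Lemma \ref{principle}. Since $W_A$ is affine, we can lift $u'(y')$ from $(W_A)_\red$ to $x\in\tG(W_A)$. By Proposition \ref{elementary} over $A$, $p(x)$ is algebraic. It is infinitesimal, and $\sigma=x-p(x)$ on $W_A$. By Lemma \ref{principle}, $\sigma$ is algebraic. It is the required extension of $y$.

Thus $Y$ commutes with base change, and its pullback to $S'$ is $Y'$. It is constructible by \cite[IX, 2.8]{sga4}. So $\Per(G)$ is a degeneration datum. Functoriality follows from that of $p$.
\end{proof}

\subsection{}
In this subsection $R$ is a normal domain, with generic point $\eta$ and fraction field $K$, and $I\ne0$.

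\begin{lem}\label{generic}
Let $M\in\DD(R)$. Then $Y_\eta$ is a constant lattice $L$, and $c^t$ extends over $S$. The map $u:L\to\tG(K)$ is symmetric for some $(\phi,\lambda)$ such that $\phi$ is injective, $N_\eta=\phi(L)^\perp$, and
\begin{enumerate}
\item[$(*)$] for every discrete valuation $v$ which is nonnegative on $R$, the map $Q_v$ is positive, and it is injective if the centre of $v$ lies in $S_0$.
\end{enumerate}
Moreover $M$ is determined by $\tG$, $N_\eta$ and $u:L\to\tG(K)$.
\end{lem}
\begin{proof}
The datum is standard over some integral, proper, surjective $S$-scheme $Z$ whose function field $K'$ is a finite normal extension of $K$. We may take the lattice $L$ to be the generic stalk. The formula $Q_v=\sum v(f_i)Q_i$ gives $(*)$ over $K'$.

Symmetry and $(*)$ also hold for the conjugates of $(\phi,\lambda)$ over $K$, hence for their sum. This sum is defined over $K$. By $(*)$ the new $\phi$ is injective, so the Galois action on $L$ is trivial. A comparison of ranks gives $N_\eta=\phi(L)^\perp$. The polarization $\lambda$ extends over $S$. So does $c^t$, because $\lambda c^t=c\phi$, the map $\lambda$ is finite, and $S$ is normal.

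As $S$ is normal, there is a natural map from $Y$ to the constant sheaf $L$. Over $Z$ it is the inclusion of Definition \ref{datum}. So it is injective. For any $v$ with centre $s$, the stalk $Y_s$ is $\ker Q_v$, and $N_s$ is the saturation of $N_\eta+Q_v(L)$. Finally $u$ is determined by its generic fibre.
\end{proof}

\begin{prop}\label{normal}
The functor $\Per$ is an equivalence for normal domains.
\end{prop}
\begin{proof}
It is faithful by Lemma \ref{descent} (a). Let $\alpha:\Per(G_1)\to\Per(G_2)$ be a morphism. It respects $N_\eta$, so it maps $T_1'$ to $T_2'$. By Fact \ref{fc} (b) it induces $h:H_1\to H_2$. Consider the extensions $\alpha_*G_1$ and $h^*G_2$ of $H_1$ by $T'_2$, over a dense open $U\subset S^\circ$ where $H_1$ is abelian. At a closed point $s\in U$, Proposition \ref{local} (c) shows that $\alpha$ induces $G_{1,s}^\an\to G_{2,s}^\an$. So the two extensions are analytically isomorphic at $s$, hence isomorphic by rigid GAGA. Their classes are sections of a power of the dual of $H_{1,U}$, so they are equal.

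By Fact \ref{fc} (a) we get $\beta:G_1\to G_2$ which induces $\alpha$ on $T'_1$ and $h$ on $H_1$. The difference $\Per(\beta)-\alpha$ is a homomorphism $\tH_1\to T'_2$ which kills the periods. At each closed $s\in U$ it factors through the proper group $H_{1,s}^\an$, so it is zero. Thus $\Per$ is full.

Now let $M\in\DD(R)$, with $L,\phi,\lambda$ as in Lemma \ref{generic}. We realize $M$ on the boundary of a generically abelian degeneration over $R[[t]]$, with ideal of definition $(I,t)$. Write $X=X'\oplus X''$ with $X'=N_\eta^\perp$. Choose $m,n>0$, a homomorphism $\psi:X'\to L$ with $\phi\psi=m$, and a symmetric isogeny $\mu:B^t\to B$ with $\lambda\mu=n$. Put $L^+=L\oplus X''$. For $\chi\in X''\subset L^+$ and $\chi'\in X'$, define
$$\phi(\chi)=mn\chi,\qquad c^t(\chi)=m\mu c(\chi),\qquad\tau(\chi,\chi')=\tau(\psi\chi',n\chi).$$
The last formula uses the canonical isomorphisms
$$\mc P(m\mu c\chi,c\chi')\cong\mc P(\mu c\chi,\lambda c^t\psi\chi')\cong\mc P(c^t\psi\chi',nc\chi).$$
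The biextension on $X''\times X''$ is symmetric, and we choose any symmetric trivialization of it over $K$. This extends $u$ to a symmetric homomorphism on $L^+$.

Choose $0\ne a\in R$ vanishing on every prime divisor at which $\tau$ has a zero or a pole. For $\chi$ in a basis of $X''$, multiply $\tau(\chi,\chi)$ by $ta^e$. At a prime divisor $D\subset V(a)$, consider the form on $L\oplus X''$ given by the orders of $\tau(\cdot,\phi\,\cdot)$. Its block on $L$ is positive semi-definite. Its mixed block vanishes on the radical of that block, by $(*)$. Its block on $X''$ is a fixed form plus $e$ times a positive definite one. So for large $e$ the form is positive semi-definite at all these $D$. At $t=0$ it is positive semi-definite with radical $L$.

It follows that $\tau(y,\phi y)$ is regular for all $y\in L^+$. It is divisible by $t$ if $y\notin L$, and it vanishes on $V(I)$ if $0\ne y\in L$. By Fact \ref{fc} (b) these data come from some $\mc G\in\DEG(R[[t]])$. Let $G$ be its restriction to $t=0$. By Theorem \ref{periods}, $\Per(G)$ is the restriction of $\Per(\mc G)$. The description of the stalks in the proof of Lemma \ref{generic} shows that its generic fibre is $u:L\to\tG(K)$, with toric lattice $\phi(L)^\perp$. Hence $\Per(G)\cong M$.
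\end{proof}

\subsection{}
It remains to add nilpotents and to glue. Let $R$ be primary with $I$ not nilpotent. Put $\bar R=R_\red$, let $K$ be its fraction field, and let $\Lambda$ be the total ring of fractions of $R$. Fix $\bar G\in\DEG(\bar R)$ and put $\bar M=\Per(\bar G)$.

Let $\Lambda'$ be an Artinian local $\Lambda$-algebra with residue field $K$. The ring $\bar R\times_K\Lambda'$ is the filtered union of its finite $R$-subalgebras $R'$, all of which have reduction $\bar R$. Let $\Def_{\bar G}(\Lambda')$ be the colimit over $R'$ of the sets of isomorphism classes of lifts of $\bar G$ to $\DEG(R')$. Define $\Def_{\bar M}(\Lambda')$ in the same way.

\begin{prop}\label{deform}
The map $\Per:\Def_{\bar G}\to\Def_{\bar M}$ is an isomorphism of functors.
\end{prop}
\begin{proof}
Flat schemes over $\bar R\times_K\Lambda'$ are obtained by gluing flat schemes over $\bar R$ and $\Lambda'$ \cite[Tag 07RX]{stacks}. So $\Def_{\bar G}$ is the deformation functor of the semi-abelian variety $\bar G_K$. The conditions of Definition \ref{datum} only depend on the reduction. So $\Def_{\bar M}$ is likewise the deformation functor of the $1$-motive $[L\to\tG_K]$.

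Neither object has infinitesimal automorphisms. Hence, for both functors, the fibres along a small extension with kernel $J$ are empty or torsors under the tangent space tensored with $J$ \cite{sch}. For $\Def_{\bar G}$ they are nonempty, because an abelian scheme and the points of its dual can always be lifted. By induction on the length, it suffices to show that the $K$-linear map on tangent spaces is bijective.

Let $H$ be the quotient of $\bar G$ in (\ref{GH}), let $V=\Lie\bar G$, and let $g$ be its rank. The first tangent space is $\Ext^1(\bar G_K,V_K)=H^1(H_K,\mc O)\otimes V_K$, of dimension $g\dim H_K$. The second is an extension of $H^1(B_K,\mc O)\otimes V_K$ by $\Hom(L,V_K)$. As $\dim H_K=\dim B_K+\rk L$, the dimensions agree. We prove injectivity.

After rescaling $\varepsilon$, an element of the kernel is a lift $G$ over $\bar R[\varepsilon]$ such that $\Per(G)$ is the trivial lift. Let $U\subset(\Spec\bar R)^\circ$ be a dense affine open set over which $H$ is abelian. The Weil restriction of $G$ from $U[\varepsilon]$ to $U$ is an extension $E$ of $\bar G_U$ by $V_U$, whose class is the given tangent vector. It is the pullback of an extension $E_H$ of $H_U$, and the class is a section of a vector bundle on $U$.

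Let $s\in U$ be closed. By Proposition \ref{local} (b), $p$ is analytic over $k(s)[\varepsilon]$. It kills the constant lift of $\Pi_s$. So it induces an analytic splitting of $E_s$. An analytic homomorphism from a torus to a vector group is zero, so this descends to a splitting of $E_{H,s}^\an$. By rigid GAGA the class of $E_H$ vanishes at $s$. Since $s$ was arbitrary, the class is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{limit} we may assume that $R$ is small. The functor and its stated properties are given by Propositions \ref{raynaud} and \ref{normalperiods}, Lemma \ref{toric} and Theorem \ref{periods}. It is additive, and it is faithful by Lemma \ref{descent} (a). If $I$ is nilpotent, both categories consist of the extensions (\ref{ext}), and there is nothing more to prove.

Let $\alpha:\Per(G_1)\to\Per(G_2)$ be a morphism, and suppose first that $R$ is primary. Put $G=G_1\times G_2$, and consider the automorphism $(x_1,x_2)\mapsto(x_1,x_2+\alpha x_1)$ of $\Per(G)$. By Proposition \ref{normal}, its reduction comes from an automorphism $\bar\beta$ of $\bar G$. The lift $G$ of $\bar G$ and its twist by $\bar\beta$ have the same image in $\Def_{\bar M}(\Lambda)$. By Proposition \ref{deform}, $\bar\beta$ lifts over a finite extension $R'\subset\Lambda$ of $R$. The lift induces the given automorphism, by the rigidity of homomorphisms of $\tG$. So $\alpha$ comes from a homomorphism over $R'$.

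A general $R$ has a finite injective map to a product of primary rings, obtained from a primary decomposition of $0$. So $\alpha$ comes from a homomorphism over some finite extension of $R$. This descends to $R$ by Lemma \ref{descent} (b). Thus $\Per$ is full.

Finally let $M\in\DD(R)$. By Propositions \ref{normal} and \ref{deform}, there is a primary modification $R\to R'$ over which $M\cong\Per(G')$. Let $\mf a$ be as in Lemma \ref{glue}. By noetherian induction $M\cong\Per(G'')$ over $R/\mf a$. By full faithfulness these isomorphisms identify $G'$ and $G''$ over $R'/\mf a$. So $G'$ and $G''$ glue to a semi-abelian scheme $G$, whose formal completion is that of $\tG$. In particular $G\in\DEG(R)$.

We have compatible isomorphisms between $\Per(G)$ and $M$ over $R'$ and $R/\mf a$. The map $\Spec R'\to S$ is finite, and an isomorphism outside $V(\mf a)$. So the isomorphisms of \'etale sheaves glue, as one sees on stalks. The result respects $u$ and $N_\bullet$, because $R\to R'\times R/\mf a$ is finite and injective. Hence $\Per(G)\cong M$.
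\end{proof}

We record two consequences for an arbitrary adic ring $R$.

\begin{cor}
Let $G_1,G_2\in\DEG(R)$ be abelian over $S^\circ$. Then $Y_1$ and $Y_2$ are locally constant on $S^\circ$, and $\Hom(G_1,G_2)$ is the group of homomorphisms $\tG_1\to\tG_2$ together with a compatible map $Y_1\to Y_2$ over $S^\circ$.
\end{cor}
\begin{proof}
We have $N_s=0$ on $S^\circ$ and $N_s=N$ on $S_0$, so the condition on $N_\bullet$ is empty. On a nonempty member of the covering in Definition \ref{datum}, $\phi$ is injective, since its kernel lies in every stalk of $Y$. So $N_s=0$ forces $Y_s=L$. Thus all specialization maps of $Y$ on $S^\circ$ are isomorphisms.
\end{proof}

\begin{cor}
Let $J\subset R$ be a closed, finitely generated, nilpotent ideal, and let $G\in\DEG(R/J)$. The lifts of $G$ to a semi-abelian scheme over $R$ correspond bijectively to the lifts of the complex $[Y\to\tG]$. No symmetry or positivity condition is imposed on the lift.
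\end{cor}
\begin{proof}
The map $\Spec R/J\to S$ is proper, finitely presented and surjective. So every lift of a degeneration datum is a degeneration datum.
\end{proof}

\begin{rmk}
Faltings and Chai also describe the cubical invertible sheaves on a degeneration over a normal base; see \cite{lan,kal} for further results on these. We have treated only the group schemes and their homomorphisms. It would be useful to have a description of invertible sheaves in the generality of Theorem \ref{main}.
\end{rmk}

\end{document}
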